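\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\bpi}{\overline\pi}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The singular set of the heat flow into buildings]{Frequency, local splitting and the singular set of the harmonic map heat flow into Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the parabolic counterpart of the regularity theorem of Gromov and Schoen. For the harmonic map heat flow from an $n$-dimensional Riemannian manifold into a Euclidean building, not necessarily discrete or locally finite, the singular points of the time slices form a set of parabolic codimension at least two. The singular set of a slice has dimension at most $n-1$ at every time, and at most $n-2$ at almost every time. These bounds are sharp. The proof rests on:
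\begin{itemize}
\item[(i)] a local monotonicity formula for the frequency, valid for all CAT(0) targets, which also yields strong unique continuation;
\item[(ii)] a splitting criterion which applies both to linear blow-ups and to a quadratic blow-up with no elliptic analogue.
\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

In their work on $p$-adic superrigidity \cite{GS}, Gromov and Schoen proved two regularity theorems for harmonic maps into a locally finite Euclidean building. The first says that such maps are Lipschitz continuous. The second says that, outside a closed set of codimension two, they locally take values in a single apartment and are therefore smooth. The first theorem was extended to all CAT(0) targets by Korevaar and Schoen \cite{KS}. The second was extended to $\R$-trees by Sun \cite{Su}, and to all Euclidean buildings by Breiner, Dees and Mese \cite{BDM}.

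The heat flow of Eells and Sampson \cite{ES} was constructed for CAT(0) targets by Jost \cite{J} and Mayer \cite{M}, as the gradient flow of the energy. Its Lipschitz continuity was established only recently, by Lin, Segatti, Sire and Wang \cite{LSSW} and by Zhang and Zhu \cite{ZZ}; see also \cite{LW}. These works give the parabolic version of the first theorem of Gromov and Schoen. The purpose of this paper is to prove the parabolic version of the second.

Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\ge1$, and let $\Om\subset M\times\R$ be open. We work with a local notion of \emph{heat flow} $u:\Om\to X$, see Definition \ref{D:flow}. It includes the gradient flows just mentioned, with fixed boundary values or in the equivariant setting. Euclidean buildings are understood in the sense of Kleiner and Leeb \cite{KL}. We denote by $\dim_{\mathcal P}$ the Hausdorff dimension for the parabolic distance $\max\{d_g(x,y),|t-s|^{1/2}\}$, so that $\dim_{\mathcal P}\Om=n+2$. For $S\subset \Om$ we let $S_t=\{x\mid (x,t)\in S\}$.

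\begin{dfn}\label{D:reg}
Let $u:\Om\to X$ be a heat flow into a Euclidean building. The \emph{singular set} $\cS$ consists of the points $(x,t)$ such that no neighborhood of $x$ is mapped by $u(\cdot,t)$ smoothly into an apartment. The \emph{space-time singular set} $\cS^*$ consists of the points no space-time neighborhood of which is mapped by $u$ smoothly into an apartment.
\end{dfn}

Thus $\cS\subset\cS^*$, and the sets $\cS_t$ and $\cS^*$ are relatively closed. The following is our main result.

\begin{thrm}[Size of the singular set]\label{main}
Let $u:\Om\to X$ be a heat flow into a Euclidean building. Then:
\begin{itemize}
\item[(i)] $\dim_{\mathcal P}\cS\le n$.
\item[(ii)] $\dim\cS_t\le n-1$ for every $t$, and $\dim\cS_t\le n-2$ for almost every $t$. When $n=1$ the latter means that $\cS_t$ is empty.
\item[(iii)] There is a meagre set $T\subset\R$ such that $\dim_{\mathcal P}\big(\cS^*\setminus(M\times T)\big)\le n$.
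\item[(iv)] If $X$ has rank one and $u$ is a gradient flow on a connected manifold, then $\dim_{\mathcal P}\cS^*\le n$.
\end{itemize}
\end{thrm}

The bounds in (i) and (ii) are attained for every $n\ge2$, and for local flows the set $T$ cannot be omitted; see Section \ref{S:app}. For time-independent maps we recover the codimension two theorems of \cite{GS}, \cite{Su} and \cite{BDM}.

The second main result concerns arbitrary CAT(0) targets. In Section \ref{S:mono} we attach to each point $z$ a Gaussian height $H(z,\tau)$, an energy $I(z,\tau)$ and a frequency $N=I/H$. A point has \emph{finite order} if $H(z,\tau)$ decays at most polynomially as $\tau\to0$. Its \emph{order} is then $\kappa(z)=N(z,0^+)\ge1$. We write $Q_r(x,t)=B_r(x)\times(t-r^2,t]$.

\begin{thrm}[Unique continuation and points of higher order]\label{order}
Let $u:\Om\to X$ be a heat flow into a complete CAT(0) space.
\begin{itemize}
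\item[(i)] Let $D\subset\Om_{t_0}$ be open and connected. Either $u(\cdot,t_0)$ is constant in $D$, or every point of $D\times\{t_0\}$ has finite order. The first alternative holds if, at some $z_0\in D\times\{t_0\}$, one has $\sup_{Q_r(z_0)}d(u,u(z_0))=O(r^m)$ for all $m$.
\item[(ii)] In each time slice, the points of finite order $\kappa>1$ form a set of dimension at most $n-1$.
\item[(iii)] The points of finite order $\kappa\notin\{1,2\}$ form a set of parabolic dimension at most $n$.
\end{itemize}
\end{thrm}

To our knowledge, the earlier parabolic results closest to Theorem \ref{main} are those of Caffarelli and Lin \cite{CL2} and Snelson \cite{Sn} on the interfaces of an $L^2$-constrained flow into a finite star. There the target has rank one and a single branch point. The parabolic version of Almgren's frequency is due to Poon \cite{P}, and its localization for linear equations goes back to \cite{EFV}. For CAT(0) targets it was introduced in \cite{LSSW}, where monotonicity is proved for global flows on $\R^n$, with an energy that includes a defect measure, and is used to obtain the Lipschitz bound. We need a local formula, because we apply it to factors of $u$ which are defined only near a point.

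As in \cite{GS}, we argue by induction on the rank. Near most points $u$ takes values in the parallel set $\R\times Y$ of a line, and $Y$ is a building of lower rank. In the elliptic theory it suffices to prove such a splitting at points of order one, since the other points form a set of codimension two. This fails for the heat flow. If $\gamma$ is a geodesic, the map
\begin{equation}\label{model}
u(x,t)=\gamma\big(t+x_1^2/2\big)
\end{equation}
has order two on $\{x_1=0\}$, a set of parabolic dimension $n+1$. We show that \eqref{model} is the only new obstruction, and that it too forces a splitting. In this case the splitting is detected by the time derivative.

The paper is arranged in the following way.
\begin{itemize}
\item Section \ref{S:flow} defines heat flows, and Section \ref{S:lip} proves the scale invariant estimates and the compactness that we need.
\item Section \ref{S:mono} establishes the almost monotonicity of the frequency.
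\item Section \ref{S:blow} classifies the blow-ups which can occur on a large set, and proves Theorem \ref{order}.
\item Section \ref{S:split} contains the splitting criterion and the proof of Theorem \ref{main}. Only here is the building structure used.
\item The Appendix, Section \ref{S:app}, verifies that gradient flows are heat flows and gives the examples.
\end{itemize}

We end with two remarks.
\begin{itemize}
\item[1)] The idea that the finiteness of the Weyl group forces a definite loss outside a parallel set comes from \cite{BDM}, where it is implemented through the nearest point projection and energy minimality. We implement it through two Busemann functions. This reduces the splitting to a scalar iteration, in the spirit of the clean-up lemma of \cite{CL1}.
\item[2)] We do not know whether part (iv) of Theorem \ref{main} holds in higher rank. Nor do we address rectifiability, for which see \cite{De}, \cite{BD} in the elliptic case.
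\end{itemize}

\section{Heat flows into CAT(0) spaces}\label{S:flow}

Let $(X,d)$ be a complete CAT(0) space. We refer to \cite{BH} for convexity of the distance, Busemann functions and ultralimits. We will use Reshetnyak's inequality \cite[Corollary 2.1.3]{KS},
\begin{equation}\label{quad}
d^2(a,b')+d^2(b,a')-d^2(a,a')-d^2(b,b')\le d^2(a,b)+d^2(a',b').
\end{equation}

A map $u\in W^{1,2}_{loc}(\Om,X)$ has a pull-back tensor $\pi$, see \cite[Sections 1.8, 1.9 and 2.3]{KS}. This is a nonnegative symmetric bilinear form with $L^1_{loc}$ coefficients. If $\Phi_h$ is the flow of a smooth space-time vector field $W$, then $h^{-2}d^2(u\circ\Phi_h,u)$ is bounded in $L^1_{loc}$ and converges weakly to $\pi(W,W)$. We set
\[
|\nabla u|^2=\tr\pi=\sum_{i=1}^n\pi(e_i,e_i),\qquad |\p_tu|^2=\pi(\p_t,\p_t),
\]
where $e_1,\dots,e_n$ is an orthonormal frame of $M$. For $\rho=d(u,P)$ one has $(W\rho)^2\le\pi(W,W)$. If $u$ is Lipschitz, Kirchheim's theorem \cite{Ki} gives, in coordinates and at almost every $z$,
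\begin{equation}\label{kir}
d\big(u(z+a),u(z+b)\big)=\pi_z(a-b,a-b)^{1/2}+o(|a|+|b|).
\end{equation}
We write $\Div$ for the divergence on $M\times\R$. A function $f$ is \emph{subcaloric} if $(\Delta-\p_t)f\ge0$ in distributions.

\begin{dfn}\label{D:flow}
A map $u\in W^{1,2}_{loc}(\Om,X)$ is a \emph{heat flow} if
\begin{equation}\label{H1}
(\Delta-\p_t)\,d^2(u,P)\ge2|\nabla u|^2\qquad\text{for every }P\in X,
\end{equation}
and if, for every smooth vector field $W$ with compact support in $\Om$,
\begin{equation}\label{H2}
\int_\Om\Big(\pi(\p_t,W)+\sum_{i=1}^n\pi(e_i,\nabla_{e_i}W)-\frac12|\nabla u|^2\Div W\Big)=0.
\end{equation}
\end{dfn}

For a real function, \eqref{H2} is the heat equation tested with $Wu$. Applying the chain rule to $(d^2(u,P)+\ve)^{1/2}$, one sees from \eqref{H1} that $d(u,P)$ is subcaloric. Hence so is $b\circ u$ for every Busemann function $b$.

Let $E(v)=\frac12\int|\nabla v|^2$. We consider maps on $M$, possibly with fixed boundary values, or equivariant maps on a covering of a closed manifold. In the latter case integrals are taken over a fundamental domain. The \emph{gradient flow} of $E$ is a curve $u(t)$, $t>0$, which is locally Lipschitz for the $L^2$ distance, has finite nonincreasing energy, and satisfies
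\begin{equation}\label{evi}
\frac1{2h}\int\Big(d^2(u(t+h),v)-d^2(u(t),v)\Big)\le E(v)-E(u(t+h))
\end{equation}
for all $t,h>0$ and all admissible $v$; see \cite{M} and \cite[Chapter 4]{AGS}. The following is proved in the Appendix.

\begin{prop}\label{P:grad}
Every gradient flow is a heat flow.
\end{prop}

\section{Lipschitz estimates and compactness}\label{S:lip}

For gradient flows, Lipschitz continuity and a two-point differential inequality were obtained in \cite{ZZ}. We need local versions which control each direction separately. In this section we work in coordinates, and we call $g$ \emph{$\ve$-flat} if it is within $\ve$ of the Euclidean metric in $C^4$. We assume $\ve\le\ve_0(n)$, and we let $e=\sum_i\pi(\p_i,\p_i)+|\p_tu|^2$. Flows on a cylinder $Q_r(z)$ are assumed to be defined in a neighborhood of its closure, and $Q_r=Q_r(0,0)$.

\begin{lemma}\label{L:boch}
Let $u$ satisfy \eqref{H1} for an $\ve$-flat metric. For every constant vector $v\in\R^{n+1}$,
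\begin{equation}\label{boch}
(\p_t-\Delta)\,\pi(v,v)\le\operatorname{div}B+B_0,\qquad |B|+|B_0|\le C\ve|v|^2e.
\end{equation}
\end{lemma}

\begin{proof}
Write $\Delta=\sum_{i=1}^nV_i^2+V_0$, where $V_1,\dots,V_n$ are the columns of $g^{-1/2}$. The first two derivatives of $V_0,\dots,V_n$ are $O(\ve)$. Let $F(z,z')=d^2(u(z),u(z'))$, and let primes denote operators acting on $z'$. Apply \eqref{quad} to the images of $z,\Phi_hz,z',\Phi_hz'$, where $\Phi_h$ is the flow of $V_i$. Dividing by $h^2$ and letting $h\to0$ gives
\[
V_iV_i'F\ge-\pi_z(V_i,V_i)-\pi_{z'}(V_i,V_i).
\]
Together with \eqref{H1} in each variable, this yields
\begin{equation}\label{two}
\Big(\sum_{i=1}^n(V_i+V_i')^2+V_0+V_0'-\p_t-\p_{t'}\Big)F\ge0.
\end{equation}
Now substitute $z'=z+hv$, with $v=(\xi,s)$. Then $\p_t+\p_{t'}$ becomes $\p_t$, and $V_i+V_i'$ becomes
\[
V_i(x)\cdot\nabla_x+h^{-1}\big(V_i(x+h\xi)-V_i(x)\big)\cdot\nabla_\xi .
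\]
As $h\to0$ this field converges smoothly to $\hat V_i=V_i+(DV_i\,\xi)\cdot\nabla_\xi$, while $h^{-2}F\to\pi_z(v,v)$ in distributions. Hence $(\sum\hat V_i^2+\hat V_0-\p_t)\pi_z(v,v)\ge0$. The left-hand side is a polynomial in $v$, so the inequality holds for each fixed $v$. Every term other than $(\Delta-\p_t)\pi(v,v)$ has a coefficient $O(\ve|v|^2)$ and at most one $x$-derivative on $\pi$. This proves \eqref{boch}.
\end{proof}

\begin{lemma}\label{L:lip}
A map satisfying \eqref{H1} is locally Lipschitz in $(x,t)$. If $u$ is a heat flow on $Q_2$ for an $\ve_0$-flat metric, then for every $P\in X$,
\begin{equation}\label{lip}
\sup_{Q_1}e\le C\sup_{Q_2}d^2(u,P).
\end{equation}
\end{lemma}

\begin{proof}
On a cylinder $Q_r(z)$ with $r\le1$ write $\pi(v,v)=\psi+\psi'$, where $\psi'$ is the heat potential of the right-hand side of \eqref{boch}, with $B,B_0$ extended by zero. Then $\psi$ is subcaloric, hence locally bounded above. Moreover,
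\[
\|\psi'\|_{L^q}\le C\ve|v|^2\|e\|_{L^p}\qquad\text{if}\quad 0\le\frac1p-\frac1q<\frac1{n+2}.
\]
Starting from $p=1$, finitely many steps give $e\in L^\infty_{loc}$. Thus $u$ is locally Lipschitz. Taking $p=q=\infty$ and applying the mean value inequality to $(\psi-k)_+$, we obtain for $k\ge0$
\begin{equation}\label{mv}
\sup_{Q_{r/2}(z)}(\pi(v,v)-k)_+\le\frac C{r^{n+2}}\int_{Q_r(z)}(\pi(v,v)-k)_++C\ve|v|^2\sup_{Q_r(z)}e.
\end{equation}
If $\ve_0$ is small, it follows that for $1\le s<s'\le3/2$,
\[
\sup_{Q_s}e\le C(s'-s)^{-n-2}\int_{Q_{3/2}}e+\frac12\sup_{Q_{s'}}e .
\]
The usual iteration gives $\sup_{Q_1}e\le C\int_{Q_{3/2}}e$.

Testing \eqref{H1} with a cut-off function bounds $\int_{Q_{7/4}}|\nabla u|^2$ by $C\sup_{Q_2}d^2(u,P)$. Next take $W=\eta^2\phi(t)\p_t$ in \eqref{H2}, where $\eta$ is a cut-off function and $\phi$ decreases from $1$ to $0$ just before $t=0$. The term containing $\phi'$ has a favorable sign, and the Cauchy--Schwarz inequality gives $\int_{Q_{3/2}}|\p_tu|^2\le C\int_{Q_{7/4}}|\nabla u|^2$. This proves \eqref{lip}.
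\end{proof}

Let now $u_j$ be heat flows into complete CAT(0) spaces $(X_j,d_j)$, on cylinders which exhaust $\R^n\times(-\infty,0]$. Suppose that the metrics converge smoothly on compact sets to the Euclidean one, and that $d_j(u_j,u_j(0))$ is locally uniformly bounded. By \eqref{lip} the $u_j$ are locally uniformly Lipschitz. Given a nonprincipal ultrafilter $\omega$, they have an ultralimit $U$, with values in the complete CAT(0) space $X_\omega=\lim_\omega(X_j,u_j(0))$. Limits of distances are taken along $\omega$, and they are locally uniform.

\begin{lemma}\label{L:cpt}
After passing to a subsequence, $\pi_j\to\bpi$ in $L^1_{loc}$, and the following hold for all $P\in X_\omega$ and $v\in\R^{n+1}$.
\begin{itemize}
\item[(a)] The functions $d(U,P)$, $d^2(U(\cdot+v),U)$ and $\bpi(v,v)$ are subcaloric, and the pull-back tensor of $U$ is at most $\bpi$.
\item[(b)] If $\bpi(v,v)\le k$ in $Q_{2r}(z)$, then $\pi_j(v,v)\le k+o(1)$ in $Q_r(z)$.
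\item[(c)] In $Q_R(z)$ one has $R^2\tr\bpi+R^4\,\bpi(\p_t,\p_t)\le C\sup_{Q_{2R}(z)}d^2(U,P)$.
\end{itemize}
\end{lemma}

\begin{proof}
By the previous proof, locally $\pi_j(v,v)=\psi_j+o(1)$ uniformly, with $\psi_j$ subcaloric and uniformly bounded. The $\psi_j$ have spatial gradients bounded in $L^2_{loc}$, and the measures $(\Delta-\p_t)\psi_j$ are locally bounded. They are therefore precompact in $L^1_{loc}$, by the Aubin--Lions lemma. This gives the convergence and shows that $\bpi(v,v)$ is subcaloric. The other two functions in (a) are subcaloric by passage to the limit, using \eqref{two} for the second. The bound on the pull-back tensor is the lower semicontinuity of length. Finally, (b) follows from \eqref{mv}, and (c) from \eqref{lip} by scaling.
\end{proof}

\section{Monotonicity of the frequency}\label{S:mono}

Let $u:\Om\to X$ be a heat flow and let $\mathcal K\subset\Om$ be compact. Fix $\varrho>0$, small compared with the injectivity radius and the distance from $\mathcal K$ to $\p\Om$. Fix also a smooth $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,\varrho]$ and $0$ on $[2\varrho,\infty)$. The constants $C,c>0$ depend on these choices, on $g$, and on the Lipschitz constant of $u$ near $\mathcal K$. For $z=(x_0,t_0)\in\mathcal K$ let
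\begin{gather*}
r=d_g(x,x_0),\qquad\tau=t_0-t\in(0,\varrho^2),\qquad\rho=d(u,u(z)),\\
G=\chi(r)(4\pi\tau)^{-n/2}e^{-r^2/4\tau},\qquad Z=r\p_r+2(t-t_0)\p_t .
\end{gather*}
With all integrals taken over the slice $t=t_0-\tau$, we define
\[
H=\int\rho^2G,\quad I=2\tau\int|\nabla u|^2G,\quad J=\int\rho\,Z\rho\,G,\quad K=\int\pi(Z,Z)\,G.
\]
Since $u$ is Lipschitz, $H\le C\tau$. Where $H>0$ we set $N=I/H$, $\ell=\log(1/H)$ and
\begin{equation}\label{defect}
\cE=\frac KH-2N\frac JH+N^2=\frac1H\int\Big(\pi(Z,Z)-(Z\rho)^2+(Z\rho-N\rho)^2\Big)G .
\end{equation}
By the Cauchy--Schwarz inequality, $\cE\ge(J/H-N)^2$.

\begin{lemma}[First variations]\label{L:var}
The functions $H$ and $I$, the latter after modification on a null set, are locally Lipschitz in $\tau>0$ and continuous in $(z,\tau)$. For almost every $\tau$ and all $\Lambda\ge1$,
\begin{equation}\label{var}
|\tau H'-J|\le C\tau(\Lambda H+\mathcal R),\quad J\ge I-C\tau\mathcal R,\quad|\tau I'-K|\le C\tau(\Lambda I+\mathcal R),
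\end{equation}
where $\mathcal R=e^{-\Lambda/8}+e^{-c/\tau}$.
\end{lemma}

\begin{proof}
Let $Y=-Z/2\tau=\p_t-\frac r{2\tau}\p_r$. The Hessian of $r^2/2$ is $g+O(r^2)$. Hence, up to terms $O(e^{-c/\tau})$ produced by $\chi$,
\[
G\p_t+\nabla G=GY,\qquad\Div(GY)=O\Big(\frac{r^2}\tau\Big)G,\qquad\nabla_{e_i}Y=-\frac{e_i}{2\tau}+O\Big(\frac{r^2}\tau\Big).
\]
For a bounded $f\ge0$, splitting the integral at $r^2=\Lambda\tau$ gives
\begin{equation}\label{tail}
\int\frac{r^2}\tau fG\le\Lambda\int fG+Ce^{-\Lambda/8}\sup f .
\end{equation}
Now $-H'=\int Y(\rho^2)G+\int\rho^2\Div(GY)$, and $\int Y(\rho^2)G=-J/\tau$. This proves the first inequality. Testing \eqref{H1} with $\phi(t)G$, $\phi\ge0$, gives $\int Y(\rho^2)G\le-I/\tau+Ce^{-c/\tau}$, which is the second.

For the third, let $D=\int|\nabla u|^2G$ and take $W=\phi(t)GY$ in \eqref{H2}. We find, in the sense of distributions in $\tau$,
\[
\frac12D'=\int\pi(Y,Y)G-\frac D{2\tau}+O\Big(\int\frac{r^2}\tau|\nabla u|^2G+e^{-c/\tau}\Big).
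\]
We multiply by $4\tau^2$ and use \eqref{tail}. The identity also shows that $I(z,\cdot)$ is locally Lipschitz, uniformly in $z$. Since its integrals over intervals are continuous in $z$, so is $I$.
\end{proof}

We will choose $\Lambda$ in terms of the height itself. Suppose that $\tau$ is small, so that $\ell\ge1$, and that $\tau\ell\le c$. With $\Lambda=8\ell$ we have $\mathcal R\le2H$. Then \eqref{var} gives $J/H-N\ge-C\tau$ and
\[
\tau N'\ge\frac KH-N\frac JH-C\tau\ell(1+N)=\cE+N\Big(\frac JH-N\Big)-C\tau\ell(1+N).
\]
Consequently, wherever $\tau\ell\le c$,
\begin{equation}\label{ode}
N'\ge\frac{\cE}\tau-C\ell(1+N),\qquad\Big|\tau\ell'+\frac JH\Big|\le C\tau\ell,\qquad -C\tau\le\frac JH-N\le\sqrt{\cE}.
\end{equation}

\begin{thrm}[Almost monotonicity]\label{T:mono}
There is $\eta>0$ with the following property. Let $z\in\mathcal K$ and $A\ge1$, and suppose that
\begin{equation}\label{start}
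H(\tau_0)>0,\qquad1+N(\tau_0)+\ell(\tau_0)\le A,\qquad A\tau_0\le\eta .
\end{equation}
Then $H>0$ and $N\le2A$ on $(0,\tau_0]$, and for $0<\tau<\tau'\le\tau_0$,
\begin{gather}
N(\tau)+\int_\tau^{\tau'}\cE\,\frac{d\sigma}\sigma\le N(\tau')+CA^2\sqrt{\tau'},\label{mono}\\
\Big|\log\frac{H(\tau')}{H(\tau)}-\int_\tau^{\tau'}N\,\frac{d\sigma}\sigma\Big|\le\sqrt{2A\log(\tau'/\tau)}+1.\label{doub}
\end{gather}
\end{thrm}

\begin{proof}
Let $L=\log(\tau_0/\tau)$, and let $(\tau_*,\tau_0]$ be the largest interval on which $\ell<4A(1+L)$. On it we have $\tau\ell\le4\eta$ and $\int\ell\,d\tau\le8\eta$. If $\eta$ is small, \eqref{ode} holds there, and Gronwall's lemma gives
\[
1+N(\tau)+\int_\tau^{\tau_0}\cE\,\frac{d\sigma}\sigma\le2A.
\]
Integrating the second relation in \eqref{ode} and using $|J/H-N|\le\sqrt\cE$, we obtain \eqref{doub} on this interval. In particular,
\[
\ell(\tau)\le A+2AL+\sqrt{2AL}+1\le3A(1+L).
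\]
By continuity $\tau_*=0$. Finally $\int_0^{\tau'}\ell\le CA\sqrt{\tau'}$, and \eqref{mono} follows from the first relation in \eqref{ode}.
\end{proof}

We let $\cF$ be the set of points $z\in\Om$ at which $\tau\log H(z,\tau)\to0$ as $\tau\to0$. A change of $\varrho$ or $\chi$ alters $H$ by $O(e^{-c/\tau})$, so $\cF$ does not depend on these choices.

\begin{cor}\label{C:fin}
The set $\cF$ is open, and \eqref{start} holds near each of its points with fixed $A$ and $\tau_0$. For $z\in\cF$ the limit $\kappa(z)=N(z,0^+)$ exists, $\kappa(z)\ge1$, and $H(z,\tau)=\tau^{\kappa(z)+o(1)}$. Thus $\cF$ is the set of points of finite order. If $(x_0,t_0)\notin\cF$, then $u(\cdot,t_0)$ is constant near $x_0$.
\end{cor}

\begin{proof}
If $z\in\cF$, then \eqref{ode} holds for all small $\tau$. Integrating it gives $\log2\cdot\min_{[\tau,2\tau]}N\le\ell(\tau)+1$. At a minimum point $\tau_0$ we therefore have $\tau_0(2+N(\tau_0)+\ell(\tau_0))\le\eta$, if $\tau$ is small. By continuity \eqref{start} holds at all nearby points. For these points the existence of $\kappa$ follows from \eqref{mono}, and the asymptotics of $H$ from \eqref{doub}. In particular they lie in $\cF$. Since $H\le C\tau$, we have $\kappa\ge1$.

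Suppose that $u(\cdot,t_0)$ is constant in no neighborhood of $x_0$. Then each ball $B_\sigma(x_0)$ contains a smaller ball on which $\rho$ is bounded below for $t$ near $t_0$. Hence $H\ge c_\sigma e^{-\sigma^2/4\tau}$ for small $\tau$. As $\sigma$ is arbitrary, $(x_0,t_0)\in\cF$.
\end{proof}

\section{Blow-up analysis and the proof of Theorem \ref{order}}\label{S:blow}

We use Almgren rescalings normalized by the Gaussian height, as in \cite{DGPT} and \cite{BG}. Since $X$ need not be locally compact, we take ultralimits, as in \cite{BDM}. Let $z_0=(x_0,t_0)\in\cF$, $\kappa=\kappa(z_0)$ and $r_j\to0$. In normal coordinates at $x_0$ set
\[
u_j(x,t)=u(r_jx,t_0+r_j^2t),\qquad X_j=\big(X,\ H(z_0,r_j^2)^{-1/2}d\big).
\]

We first claim that, for small $R$,
\begin{equation}\label{sup}
\sup_{Q_R(z_0)}\rho^2\le CH(z_0,4R^2).
\end{equation}
The Dirichlet heat kernel of $B_\varrho(x_0)$ is at most $Cs^{-n/2}e^{-d_g(x,y)^2/5s}$ for small $s$, see \cite{LY}. Since $\rho$ is bounded and subcaloric, for $(x,t)\in Q_R(z_0)$ we have
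\[
\rho(x,t)\le CR^{-n}\int_{B_\varrho(x_0)}e^{-d_g(x,y)^2/20R^2}\rho(y,t_0-4R^2)\,dy+Ce^{-c/R^2}.
\]
The first term is at most $CH(z_0,4R^2)^{1/2}$ by the Cauchy--Schwarz inequality, because $\frac2{20}>\frac1{16}$. So is the second, because $z_0$ has finite order. This proves \eqref{sup}.

By \eqref{sup}, \eqref{doub} and \eqref{lip}, there is $m$ such that
\begin{equation}\label{growth}
d_j(u_j,u_j(0))+|\nabla u_j|\le CR^m\quad\text{in }Q_R,\qquad1\le R\le c/r_j .
\end{equation}
Thus Lemma \ref{L:cpt} applies. We call the resulting pair $(U,\bpi)$ a \emph{blow-up} at $z_0$, and we write $\rho_a=d(U,U(a))$. The region $|x|\ge c/r_j$ contributes an exponentially small amount to the rescaled Gaussian integrals. By \eqref{growth} we may therefore pass to the limit in them. With $G$ now the Euclidean Gaussian, we obtain for almost every $\tau>0$
\begin{equation}\label{norm}
\int_{t=-1}\rho_0^2\,G=1,\qquad2\tau\int_{t=-\tau}\tr\bpi\;G=\kappa\int_{t=-\tau}\rho_0^2\,G .
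\end{equation}
In particular $U$ is not constant.

We call $a=(x_a,t_a)$ a \emph{center} of the blow-up if it is the limit, after rescaling, of points $z_j\in Q_{r_j}(z_0)$ with $\liminf\kappa(z_j)\ge\kappa$. The origin is always a center. Let $\delta_\la(x,t)=(\la x,\la^2t)$ and $Z_a=(x-x_a)\cdot\nabla+2(t-t_a)\p_t$.

\begin{lemma}[Homogeneity]\label{L:hom}
Let $a$ be a center.
\begin{itemize}
\item[(a)] One has $\bpi(Z_a,Z_a)=\kappa^2\rho_a^2$ for $t<t_a$. If $z=(x,t)$ with $t\le t_a$ and $0\le\la\le1$, then $U(a+\delta_\la(z-a))$ is the point of the segment $[U(a),U(z)]$ at distance $\la^\kappa\rho_a(z)$ from $U(a)$.
\item[(b)] For all $z\in\R^n\times(-\infty,0]$ and $0<\mu\le1$,
\begin{equation}\label{trans}
d\big(U(z),U(z+\delta_\mu a)\big)\le\mu^\kappa\rho_0(a).
\end{equation}
\item[(c)] If $\kappa>1$, then $U$ is invariant under translations in the direction $x_a$.
\end{itemize}
\end{lemma}

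\begin{proof}
(a) Fix $R$ and a small $\tau'$. For $\tau\le Rr_j^2$, two applications of \eqref{mono} and the continuity of $N(\cdot,\tau')$ give
\[
\kappa(z_j)+\int_0^\tau\cE(z_j,\sigma)\frac{d\sigma}\sigma\le N(z_j,\tau)+o(1)\le N(z_0,\tau')+C\sqrt{\tau'}+o(1).
\]
Let $j\to\infty$ and then $\tau'\to0$. We find that $N(z_j,\cdot)\to\kappa$ uniformly on $(0,Rr_j^2]$, and that the integral tends to $0$. On this interval $H(z_j,\cdot)\le C_RH(z_0,r_j^2)$, by \eqref{growth}. Let $\rho_j$ be the distance in $X_j$ from $u_j$ to $u(z_j)$. By \eqref{defect},
\[
\pi_j(Z_a,Z_a)-(Z_a\rho_j)^2\to0,\qquad(Z_a\rho_j-\kappa\rho_j)^2\to0
\]
in $L^1_{loc}(\{t<t_a\})$. Hence $Z_a\rho_a=\kappa\rho_a$ and $\bpi(Z_a,Z_a)=\kappa^2\rho_a^2$.

Put $z_\la=a+\delta_\la(z-a)$. The first identity gives $\rho_a(z_\la)=\la^\kappa\rho_a(z)$. The second, together with Lemma \ref{L:cpt}(a), gives $d(U(z_\la),U(z))\le(1-\la^\kappa)\rho_a(z)$ for almost every $z$, and so for all $z$. The assertion follows.

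(b) Let $z$ have $t<0$. For small $\la$ we may apply (a) to $\delta_{1/\la}z$ with both centers $0$ and $a$. By convexity of the distance,
\[
d\big(U(z),U(z+a-\delta_\la a)\big)\le(1-\la^\kappa)\rho_0(a).
\]
Letting $\la\to0$ gives \eqref{trans} for $\mu=1$. The geodesic contraction towards $U(0)$ with ratio $\mu^\kappa$ is $\mu^\kappa$-Lipschitz and maps $U(z)$ to $U(\delta_\mu z)$. This gives the general case.

(c) Apply \eqref{trans} $k$ times with $\mu=\sigma/k$, where $\sigma>0$, and let $k\to\infty$.
\end{proof}

By homogeneity and Lemma \ref{L:cpt}(c),
\begin{equation}\label{gradU}
\tr\bpi\le CR^{2\kappa-2},\qquad\bpi(\p_t,\p_t)\le CR^{2\kappa-4}\qquad\text{in }Q_R .
\end{equation}
Letting $R\to\infty$, we see that if $\kappa<2$ then $\bpi(\p_t,\cdot)=0$ and $U$ is independent of $t$.

\begin{prop}[Classification]\label{P:class}
Let $(U,\bpi)$ be a blow-up at a point of order $\kappa$.
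\begin{itemize}
\item[(a)] If $\kappa=1$, then $U=U(x)$, the tensor $\bpi$ is a constant quadratic form $q\ne0$ on $\R^n$, and $d^2(U(x),U(y))=q(x-y)$.
\item[(b)] If $\kappa>1$, then $U$ is not a function of $t$ alone, nor of $x_1$ alone.
\item[(c)] Suppose that $\kappa>1$, that $U=U(x_1,t)$, and that some center $a$ has $t_a<0$. Then $\kappa=2$. After multiplying the distance by a constant, there is a unit speed geodesic $c:(-\infty,0]\to X_\omega$ such that
\[
U(x,t)=c\big(t+x_1^2/2\big)\qquad\text{whenever}\quad t+x_1^2/2\le0.
\]
\end{itemize}
\end{prop}

\begin{proof}
(a) Let $e_1,\dots,e_n$ be any orthonormal basis. The functions $\bpi(e_i,e_i)$ are subcaloric, and bounded by \eqref{gradU}. By \eqref{norm} and homogeneity, the Gaussian mean of their sum equals $1/2$ for almost every $\tau$. The derivative of this mean is the integral of $G$ against the nonnegative measure $\sum_i(\Delta-\p_t)\bpi(e_i,e_i)$. Hence each $\bpi(e_i,e_i)$ is a bounded ancient caloric function, and so it is constant.

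Thus $\bpi=q$, and $\rho_0^2(x)=q(x)$ by Lemma \ref{L:hom}(a). In particular $q\ne0$. The subharmonic function $x\mapsto d^2(U(x+y),U(x))$ is at most $q(y)$, with equality at $x=0$. It is constant by the strong maximum principle.

(b) If $U=U(t)$, the subcaloric function $t\mapsto d(U(t),U(s))$ is nonincreasing and vanishes at $t=s$. Then $U$ is constant, a contradiction. If $U=U(x_1)$, we may assume that $\rho_0(1)>0$. On $(0,1)$ the function $d(U(x_1),U(1))=\rho_0(1)(1-x_1^\kappa)$ is then strictly concave, although it is subharmonic.

(c) We write $x$ for $x_1$. By (b), $U$ depends on $t$, so $\kappa\ge2$. By Lemma \ref{L:hom}(c), inequality \eqref{trans} reads
\[
d\big(U(x,t),U(x,t+\mu^2t_a)\big)\le\mu^\kappa\rho_0(0,t_a).
\]
If $\kappa>2$, this makes $U$ independent of $t$. Hence $\kappa=2$, and $U$ is Lipschitz in $t$ with constant $\rho_0(0,-1)$. This constant must be positive, and we normalize it to be $1$. By homogeneity $c(t)=U(0,t)$ is a unit speed geodesic.

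For $k>0$ the subcaloric function $d^2(U(x,t),U(x,t-k))$ is at most $k^2$, with equality on $\{x=0\}$. It is therefore constant, and each curve $t\mapsto U(x,t)$ is a unit speed geodesic ray. The function $t\mapsto d(U(x,t),c(t))$ is convex, and it is $O(|t|^{1/2})$ as $t\to-\infty$ by \eqref{gradU}. Hence it is bounded, and all these rays are asymptotic.

Let $b$ be their Busemann function, normalized by $b(c(t))=t$. Then $b(U(x,t))=t+h(x)$. Since this function is subcaloric, $h''\ge1$. Moreover $|h(x)|\le\rho_0(x,0)=k_\pm x^2$ for $\pm x\ge0$, with constants $k_\pm$. It follows that $h(x)\ge x^2/2$.

On the other hand, $\psi=d(U,U(\pm1,0))$ is subcaloric and $1$-Lipschitz in $t$. Hence $\p_x^2\psi\ge-1$ on every time slice, including $t=0$ by continuity. There $\psi=k_\pm(1-x^2)$ for $0<\pm x<1$, so $k_\pm\le1/2$. We conclude that
\[
b(U(x,0))=d(U(x,0),c(0))=x^2/2 .
\]
Thus $b$ decreases at unit rate along the segment from $U(x,0)$ to $c(0)$ followed by $c$. This path is therefore a geodesic ray asymptotic to $c$. Such a ray from $U(x,0)$ is unique, so it coincides with $t\mapsto U(x,t)$.
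\end{proof}

A large set produces a blow-up with many centers. The next lemma is a form of the dimension reduction of Federer and Almgren; for parabolic versions see \cite{W} and \cite{Ch}.

\begin{lemma}\label{L:dim}
Let $S\subset\cF$.
\begin{itemize}
\item[(a)] If $\dim_{\mathcal P}S>n$, there are a blow-up at a point of $S$ and a set $\Sigma$ of centers, each a limit of rescaled points of $S$, with the following properties. The vectors $x_a$, $a\in\Sigma$, span a space of dimension at least $n-1$, and $t_a<0$ for some $a\in\Sigma$.
\item[(b)] If $S$ lies in a time slice and $\dim S>n-1$, there is a blow-up at a point of $S$ for which the vectors $x_a$, with $a$ a center, span $\R^n$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cH^s$ be the parabolic Hausdorff measure, defined with sums of $s$-th powers of diameters. Choose $s>n$ in case (a), and $s>n-1$ in case (b), with $\cH^s(S)>0$. We claim that for every $S'\subset S$,
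\begin{equation}\label{dens}
\limsup_{r\to0}r^{-s}\cH^s_\infty(S'\cap Q_r(z))\ge2^{-s-1}\qquad\text{for $\cH^s$-a.e. }z\in S'.
\end{equation}
Let $S''$ be a relatively compact set of points of $S'$ at which the quotient is below $2^{-s-1}$ for all $r\le2\delta$. It suffices to show that $\cH^s(S'')=0$. Let $F\subset S''$ have diameter $\sigma\in(0,\delta]$, and choose $z\in F$ whose time is within $\ve$ of the supremum over $F$. Then $F$ is covered by $Q_{2\sigma}(z)$ and a bounded slab of thickness $\ve$. In case (a) the content of the slab is $O(\ve^{(s-n)/2})$, and in case (b) the slab is not needed. Hence $\cH^s_\delta(F)=\cH^s_\infty(F)\le\sigma^s/2$. Summing over a cover gives $\cH^s_\delta(S'')\le\frac12\cH^s_\delta(S'')$, which proves \eqref{dens}.

Apply \eqref{dens} to the sets $S^\alpha=\{z\in S\mid\kappa(z)>\alpha\}$, with $\alpha$ rational. We find $z_0\in S$, $\alpha_j\uparrow\kappa(z_0)$ and $r_j\to0$ such that
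\[
\cH^s_\infty(S^{\alpha_j}\cap Q_{r_j}(z_0))\ge2^{-s-2}r_j^s.
\]
Along a subsequence, the closures of the rescaled sets converge in the Hausdorff distance to a compact set $\Sigma$ of centers. Every open cover of $\Sigma$ eventually covers these sets, so $\cH^s(\Sigma)>0$. In case (a), $\Sigma$ is therefore contained neither in $\{t=0\}$ nor in $V\times\R$ with $\dim V\le n-2$. In case (b) it lies in no hyperplane of $\{t=0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
If (ii) failed, Lemmas \ref{L:dim}(b) and \ref{L:hom}(c) would give a blow-up with $\kappa>1$ which depends only on $t$. This contradicts Proposition \ref{P:class}(b). If (iii) failed, Lemmas \ref{L:dim}(a) and \ref{L:hom}(c) would give, after a rotation, a blow-up with $\kappa\ne2$ satisfying the hypotheses of Proposition \ref{P:class}(c). This is again impossible.

For (i), let $D'\subset D$ be the open set where $u(\cdot,t_0)$ is locally constant. By Corollary \ref{C:fin}, $D$ is covered by $D'$ and the open set $\cF_{t_0}$. If these sets intersected, then by (ii) the intersection would contain a point of order one. By Proposition \ref{P:class}(a), a blow-up at that point is not constant on $\{t=0\}$, contrary to the definition of $D'$. The dichotomy now follows from the connectedness of $D$. Finally,
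\[
H(z_0,\tau)\le C\sup_{Q_{\tau^{1/4}}(z_0)}\rho^2+Ce^{-c/\sqrt\tau},
\]
so a point at which $\rho$ vanishes to infinite order does not belong to $\cF$.
\end{proof}

\section{Local splitting and the proof of Theorem \ref{main}}\label{S:split}

From now on $X$ is a Euclidean building. We use the following facts from \cite[Section 4.1.2, Propositions 4.6.1 and 4.8.1].
\begin{itemize}
\item[(B1)] $X$ is a complete CAT(0) space. Its apartments are isometric to $\R^m$, where $m$ is the rank. Every segment and every flat lies in an apartment.
\item[(B2)] Every oriented segment, ray or line has a \emph{type} in the quotient of $\mathbb S^{m-1}$ by the finite Weyl group. In an apartment, the type is the class of the direction. Asymptotic rays have the same type. The angle between two rays with a common origin belongs to a finite set which depends only on their types.
\item[(B3)] The union $P_\gamma$ of the lines parallel to a line $\gamma$ is closed and convex. It is isometric to $\R\times Y$, where $Y$ is a Euclidean building of rank $m-1$. A building of rank zero is a point.
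\end{itemize}
We say that $u$ \emph{splits} at $z$ if it maps a space-time neighborhood of $z$ into some $P_\gamma$. For a unit speed line $\gamma$ we set
\[
b^\pm=\lim_{s\to\infty}\big(d(\cdot,\gamma(\pm s))-s\big),\qquad w=b^++b^-\ge0,\qquad\beta=\tfrac12(b^--b^+).
\]
The function $\beta$ is $1$-Lipschitz. On $P_\gamma$ it is the first coordinate, and $w=0$ there.

\begin{lemma}\label{L:gap}
One has $\{w=0\}=P_\gamma$. There is $\la<1$, depending only on the Weyl group and the type of $\gamma$, such that $\beta$ is locally $\la$-Lipschitz in $\{w>0\}$.
\end{lemma}

\begin{proof}
Let $c^\pm$ be the rays from a point $P$ asymptotic to the two ends of $\gamma$. If $w(P)=0$, then
\[
d(c^+(s),c^-(s))\ge b^+(c^-(s))-b^+(c^+(s))\ge-b^-(c^-(s))-b^+(c^+(s))=2s.
\]
So the two rays form a line parallel to $\gamma$, and $P\in P_\gamma$.

If $w(P)>0$, the rays do not form a line, and their angle is less than $\pi$. By (B2) it is at most some $\alpha<\pi$ which depends only on the Weyl group and the type of $\gamma$. Consider a unit speed geodesic leaving $P$ at angles $\alpha^\pm$ with $c^\pm$. By the first variation formula, the right derivative of $b^\pm$ along it is $-\cos\alpha^\pm$. Since $|\alpha^+-\alpha^-|\le\alpha$, the right derivative of $\beta$ has modulus at most $\la=\sin(\alpha/2)$. We conclude by integrating along geodesics in a ball contained in $\{w>0\}$.
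\end{proof}

\begin{prop}[Splitting criterion]\label{P:eps}
Let $(v,p)$ be either $(\p_1,\,x_1)$ or $(\p_t,\,t+x_1^2/2)$. For each type there is $\delta>0$, unchanged when the distance of $X$ is rescaled, with the following property. Let $\gamma$ be a line of this type, and let $u$ be a heat flow on $Q_1$ for a $\delta$-flat metric. If
\[
|b^\pm(u)\pm p|\le\delta\quad\text{and}\quad\pi(v,v)\le1+\delta\qquad\text{in }Q_1,
\]
then $u(Q_{1/2})\subset P_\gamma$.
\end{prop}

\begin{proof}
We write $w,\beta$ for $w\circ u,\beta\circ u$. The functions $w$ and $\frac12w\pm\beta$ are subcaloric. Fix $z\in Q_{1/2}$, and let
\[
r_k=4^{-k}/2,\qquad Q^k=Q_{r_k}(z),\qquad\tilde Q^k=Q_{r_k/2}(z),\qquad w_k=\sup_{Q^k}w.
\]
We prove by induction that
\begin{equation}\label{decay}
w_k\le2\delta\,64^{-k}.
\end{equation}
This gives $w(z)=0$, and hence the proposition. The case $k=0$ follows from the hypothesis. Assume \eqref{decay} for the indices $0,\dots,k$.

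Let $h_i$ be the caloric function in $Q^i$ which equals $\beta$ on the parabolic boundary. By the maximum principle, $\pm\beta\le\frac12w\pm\beta\le\frac12w_i\pm h_i$. That is,
\begin{equation}\label{repl}
|\beta-h_i|\le w_i/2\qquad\text{in }Q^i .
\end{equation}
In particular $|h_0-p|\le2\delta$. Since $(\p_t-\Delta)p=O(\delta)$ in $C^2$, interior estimates give $|\p_vh_0-1|\le C\delta$ in $\tilde Q^0$. For $1\le i\le k$, the function $h_i-h_{i-1}$ is caloric in $Q^i$ and bounded there by $w_{i-1}$. Hence
\[
|\p_v(h_i-h_{i-1})|\le Cr_i^{-2}w_{i-1}\le C\delta\,4^{-i}\qquad\text{in }\tilde Q^i .
\]
Summing, we obtain $|\p_vh_k-1|\le C\delta$ in $\tilde Q^k$, with $C=C(n)$. By \eqref{repl} and the divergence theorem, the mean of $\p_v(\beta-h_k)$ over $\tilde Q^k$ is $O(r_k^{-2}w_k)=O(\delta)$. Therefore the mean of $\p_v\beta$ over $\tilde Q^k$ is at least $1-C\delta$.

On the other hand, $\p_v\beta\le1+\delta$ almost everywhere. By Lemma \ref{L:gap}, $\p_v\beta\le\la(1+\delta)$ almost everywhere in $\{w>0\}$. It follows that
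\[
\frac{|\{w>0\}\cap\tilde Q^k|}{|\tilde Q^k|}\le\frac{C\delta}{1-\la}.
\]
The mean value inequality for $w$ now gives $w_{k+1}\le C\delta(1-\la)^{-1}w_k$. For small $\delta$ this is at most $w_k/64$.
\end{proof}

The constant $\delta$ degenerates as the type approaches a wall, so we need to approximate with lines of a fixed type.

\begin{lemma}\label{L:lines}
Let $c$ be a unit speed line or ray in $X_\omega$, defined on $\R$ or on $(-\infty,0]$. There are unit speed lines $\gamma_j$ in $X_j$, all of the same type, such that $\lim_\omega\gamma_j(s)=c(s)$ for every $s$ in the domain of $c$.
\end{lemma}

\begin{proof}
Segments joining representatives of $c(s_1)$ and $c(s_2)$ converge to $c|_{[s_1,s_2]}$, by uniqueness of geodesics. A diagonal argument gives segments which converge to all of $c$. By (B1) they extend to lines $\gamma_j$ in apartments $A_j$. Their types have an ultralimit $\theta$. We rotate $\gamma_j$ in $A_j$ about $\gamma_j(0)$, by an angle which tends to $0$ along $\omega$, so that its type becomes $\theta$. This does not change the limit.
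\end{proof}

\begin{prop}\label{P:split}
\begin{itemize}
\item[(a)] A heat flow into $X$ splits at every point of order one.
\item[(b)] The set $\mathcal N$ of points of $\cF$ at which it does not split satisfies $\dim_{\mathcal P}\mathcal N\le n$, and $\dim\mathcal N_t\le n-1$ for every $t$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Take a blow-up at a point $z_0$ of order one. We replace $u_j(x,t)$ by $u_j(x,t+s_j)$, with $s_j>0$ so small that the limits $U$ and $\bpi$ are unchanged. After rotating the coordinates and multiplying the distance by a constant, the form in Proposition \ref{P:class}(a) is $q(x)=x_1^2+q'(x_2,\dots,x_n)$. Apply Lemma \ref{L:lines} to $c(s)=U(se_1)$, and let $b_j^\pm$ be the Busemann functions of $\gamma_j$. For every $R>0$,
\[
\lim\nolimits_\omega b_j^\pm(u_j(x,t))\le d(U(x),c(\pm R))-R=q(x\mp Re_1)^{1/2}-R.
\]
The right-hand side tends to $\mp x_1$ as $R\to\infty$. Since $b_j^++b_j^-\ge0$, we conclude that $b_j^\pm(u_j)\to\mp x_1$, uniformly in $Q_1$. By Lemma \ref{L:cpt}(b), $\pi_j(\p_1,\p_1)\le1+o(1)$ in $Q_1$. Hence Proposition \ref{P:eps} applies for some large $j$. Because of the time shift, $Q_{1/2}$ corresponds to a full neighborhood of $z_0$.

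(b) By (a) we have $\kappa>1$ on $\mathcal N$, and the bound on $\mathcal N_t$ follows from Theorem \ref{order}(ii). Suppose that $\dim_{\mathcal P}\mathcal N>n$. Lemmas \ref{L:dim}(a) and \ref{L:hom}(c) give, after a rotation, a blow-up as in Proposition \ref{P:class}(c). Its center $a$, with $t_a<0$, is a limit of rescaled points of $\mathcal N$. Since $U$ is invariant in the direction $x_a$ and depends on $x_1$, the first coordinate of $x_a$ is zero. Let $\gamma_j$ be given by Lemma \ref{L:lines} for the ray $c$, and let $\delta$ be the constant of Proposition \ref{P:eps} for their type.

For small $\sigma>0$ put $a'=a+(0,\sigma^2/8)$. In $Q_{4\sigma}(a')$ we have $U=c(t+x_1^2/2)$. Thus $\rho_0\le|t|$ there, and the oscillation of $U$ is at most $C\sigma^2$. By Lemma \ref{L:cpt}(c), $\tr\bpi\le C\sigma^2$ in $Q_{2\sigma}(a')$. Since $2t\p_t=Z_0-x\cdot\nabla$, Lemma \ref{L:hom}(a) gives in this cylinder
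\[
2|t|\,\bpi(\p_t,\p_t)^{1/2}\le2\rho_0+C\sigma|x|\le2|t|+C\sigma .
\]
As $t_a<0$, we can fix $\sigma$ so small that $\bpi(\p_t,\p_t)\le1+\delta/2$ in $Q_{2\sigma}(a')$. By Lemma \ref{L:cpt}(b), $\pi_j(\p_t,\p_t)\le1+\delta$ in $Q_\sigma(a')$ for large $j$. Moreover $b_j^\pm(u_j)\to\mp(t+x_1^2/2)$ uniformly there.

We rescale $Q_\sigma(a')$ to $Q_1$, multiply the distance by $\sigma^{-2}$, and reparametrize $\gamma_j$ accordingly. Proposition \ref{P:eps} with $v=\p_t$ shows that $u_j$ maps $Q_{\sigma/2}(a')$ into $P_{\gamma_j}$ for infinitely many $j$. This cylinder is a neighborhood of $a$, so it contains rescaled points of $\mathcal N$ for all large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first prove the following statement by induction on the rank.

\medskip
\noindent\textbf{Claim.} There are a set $\mathcal Z\subset\Om$ and countably many open cylinders $B_i\times I_i\subset\Om$ such that:
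\begin{itemize}
\item $\dim_{\mathcal P}\mathcal Z\le n$, and $\dim\mathcal Z_t\le n-1$ for every $t$;
\item on $B_i\times I_i$ the map $u=(f_i,u_i)$ takes values in a convex subset $\R^{k_i}\times Y_i$ of $X$, where $f_i$ is caloric and $u_i$ is a heat flow;
\item $\Om\setminus\mathcal Z\subset\bigcup_iB_i\times T_i$, where $T_i=\{t\in I_i\mid u_i(\cdot,t)\text{ is constant in }B_i\}$.
\end{itemize}
\medskip

In rank zero there is nothing to prove. In positive rank, the points outside $\cF$ are covered by cylinders from a countable basis, with $k_i=0$ and $u_i=u$, by Corollary \ref{C:fin}. We put $\mathcal N$ into $\mathcal Z$, as Proposition \ref{P:split} allows.

The remaining points are covered by countably many cylinders on which $u=(\beta,u')$ takes values in some $P_\gamma=\R\times Y$. There $\pm\beta=b^\mp(u)$, so $\beta$ is caloric. The pull-back tensor of $u$ is the sum of $d\beta\otimes d\beta$ and that of $u'$. The function $\beta$ satisfies \eqref{H2}, and it satisfies \eqref{H1} with equality. By subtraction, $u'$ is a heat flow into $Y$. The inductive hypothesis applied to $u'$ completes the proof of the Claim.

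If $t\in T_i$, then $u(\cdot,t)$ maps $B_i$ smoothly into a flat, and hence into an apartment. Thus $\cS\subset\mathcal Z$. This proves (i) and the first half of (ii). The second half follows from (i) and the slicing inequality
\[
\int^*\cH^{s-2}(\cS_t)\,dt\le C\,\cH^s(\cS)=0,\qquad s>n,\quad s\ge2.
\]

Each $T_i$ is closed in $I_i$, so $T=\bigcup_i\p T_i$ is meagre. On an open interval contained in $T_i$ the flow $u_i$ depends only on $t$. It is then constant, as in the proof of Proposition \ref{P:class}(b). Hence $\cS^*\subset\mathcal Z\cup(M\times T)$, which proves (iii).

In rank one $P_\gamma=\gamma$, so $\cS^*\cap\cF\subset\mathcal N$. Let $u$ be a gradient flow on a connected manifold, and let $(x,t)\notin\cF$. By Theorem \ref{order}(i), $u(t)$ is constant. By \eqref{evi} with $v=u(t)$, the flow stays equal to this constant at all later times. Thus $\cS^*\setminus\cF$ lies in a single time slice, which has parabolic dimension $n$. This proves (iv).
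\end{proof}

\section{Appendix}\label{S:app}

We first prove Proposition \ref{P:grad}. For the Dirichlet problem, the Sobolev regularity and inequality \eqref{H1} are also contained in \cite{ZZ}.

\begin{proof}[Proof of Proposition \ref{P:grad}]
The energy bound and the Lipschitz continuity of $t\mapsto u(t)$ bound all space-time difference quotients of $u$ in $L^2_{loc}$. Hence $u\in W^{1,2}_{loc}$. It suffices to use test functions and fields supported in $B\times I$, where $B$ is a small ball and $I\subset(0,\infty)$ is a compact interval. In the equivariant case, competitors are extended equivariantly.

Let $\rho=d(u,P)$, let $\eta\ge0$ be a test function, and put $\la=1-\ve\eta$. Let $v$ be the point of $[P,u]$ at distance $\la\rho$ from $P$. Triangle comparison gives $|\nabla v|^2\le\la^2|\nabla u|^2+\nabla\la\cdot\nabla(\la\rho^2)$, so that
\[
E(v(t))-E(u(t))\le-\ve\int\Big(\eta|\nabla u|^2+\frac12\nabla\eta\cdot\nabla\rho^2\Big)+C\ve^2 .
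\]
By the triangle inequality, $d(u(t+h),v(t))-d(u(t),v(t))\ge\rho(t+h)-\rho(t)$. Since $d(u(t),v(t))=\ve\eta\rho(t)$, this implies
\[
d^2(u(t+h),v(t))-d^2(u(t),v(t))\ge2\ve\eta\rho(t)\big(\rho(t+h)-\rho(t)\big).
\]
We insert these estimates in \eqref{evi} and integrate over $I$. Letting $h\to0$, dividing by $\ve$ and letting $\ve\to0$, we obtain \eqref{H1}. By Lemma \ref{L:lip}, $u$ is locally Lipschitz.

Next let $u_\ve=u\circ\Phi_\ve$, where $\Phi_\ve$ is the flow of $W$. A change of variables shows that
\[
\lim_{\ve\to0}\frac1\ve\int_I\big(E(u_\ve(t))-E(u(t))\big)dt=\int\Big(\sum_i\pi(e_i,\nabla_{e_i}W)-\frac12|\nabla u|^2\Div W\Big).
\]
Call this quantity $\mathcal V(W)$. Fix $\mu>0$ and let $h=\mu\ve$. Apply \eqref{evi} between the times $t-h$ and $t$ with $v=u_\ve(t)$, integrate over $I$, and divide by $\ve$. The complement of $B$ contributes at least $-C\mu$ to the left-hand side, because $u$ is Lipschitz in $L^2$. By \eqref{kir} and dominated convergence, the contribution of $B$ tends to
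\[
\frac1{2\mu}\int_{B\times I}\big(\pi(W,W)-\pi(W+\mu\p_t,W+\mu\p_t)\big).
\]
Letting $\mu\to0$ gives $-\int\pi(\p_t,W)\le\mathcal V(W)$. Replacing $W$ by $-W$ yields \eqref{H2}.
\end{proof}

We finish with three examples. They use the fact that a caloric map into a geodesic line $\gamma$ is a heat flow, since $d^2(\gamma(s),P)-s^2$ is convex.

\medskip
\noindent\textbf{Example 1.} Take the harmonic map from $\R^2$ to a tripod whose distance from the vertex is $|\operatorname{Re}(x_1+ix_2)^{3/2}|$, see \cite{GS}. Regard it as a time-independent flow on $\R^n$. Then $\cS=\{x_1=x_2=0\}$ has parabolic dimension $n$, and all its slices have dimension $n-2$.

\medskip
\noindent\textbf{Example 2.} Let $L_0,L_+,L_-$ be the edges of a tripod, and let $p=t+x_1^2/2$. For $t\le0$ let $u$ be the point at distance $|p|$ from the vertex, on $L_0$ if $p\le0$, and on $L_\pm$ if $p>0$ and $\pm x_1>0$. For $t>0$ let $u$ be the caloric extension of $x_1|x_1|/2$, with values in the line $L_-\cup L_+$.

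This map is locally Lipschitz. Outside $\{x_1=t=0\}$ it is locally a caloric map into a line. That set has Euclidean codimension two, so a cut-off argument shows that $u$ is a heat flow. Here $\cS_0=\{x_1=0\}$ has dimension $n-1$.

\medskip
\noindent\textbf{Example 3.} Let $X$ consist of three lines glued at their origins, and let $F\subset[0,1]$ be the Smith--Volterra--Cantor set, which has positive measure. For each gap $J$ of $F$ choose a nonzero Tychonoff solution of the heat equation supported in $\R^n\times J$, with $C^1$ norm at most $1$ on $B_1\times J$. Place it in one of the three lines, according to the generation of $J$ modulo $3$. Let $u$ be the origin at all other times.

Then $u$ is Lipschitz on $B_1\times\R$, and summing \eqref{H1} and \eqref{H2} over the gaps shows that it is a heat flow. Caloric functions are analytic in $x$, so the image of any neighborhood of a point of $B_1\times F$ meets all three lines away from the origin. Thus $B_1\times F\subset\cS^*$, although $\cS$ is empty. The set $T$ in Theorem \ref{main}(iii) is therefore necessary for local flows, and it may have positive measure.

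\end{document}
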